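# Capillary–gravity solitary waves of every subcritical speed, and their transverse instability

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct large-amplitude irrotational solitary water waves with surface tension. If the Bond number is at least 1/2, there is a smooth, non-overhanging solitary wave for every Froude number $0<F<1$. The threshold 1/2 is sharp. As $F\to0$ the trough approaches the bed and the maximal inclination tends to an explicit angle. These waves have Morse index one and are linearly unstable to transverse perturbations in exactly one band of wave numbers. We also obtain waves far below the critical speed for some Bond numbers less than 1/3.

## 1. Introduction

Choose units in which density, gravity and undisturbed depth equal 1. Let $\sigma>0$ be the Bond number, $F$ the Froude number, and $\lambda=F^2$. The fluid occupies $\Omega=\{-1<y<\eta(x)\}$, and $d=1+\eta$ is the local depth. Let $\chi\in H^1(\Omega)$ be harmonic, with $\chi=0$ on the bed and $\chi=\eta$ on the surface. The relative stream function is $F\psi$, where $\psi=1+y-\chi$.

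A **solitary wave** is a nonzero $\eta\in H^\infty(\mathbb R)=\bigcap_m H^m(\mathbb R)$ with $\eta>-1$ such that
$$
\frac\lambda2\big(|\nabla\psi|^2-1\big)+\eta-\sigma\Big(\frac{\eta'}{\sqrt{1+\eta'^2}}\Big)'=0\quad\text{on }y=\eta. \tag{1.1}
$$
All waves in this paper are therefore graphs. We write $\Theta=\max|\arctan\eta'|$. Solitary waves are critical points of
$$
I(\eta)=\int\Big[\sigma\big(\sqrt{1+\eta'^2}-1\big)+\tfrac12\eta^2\Big]dx-\lambda k(\eta),\qquad k(\eta)=\frac12\iint_\Omega|\nabla\chi|^2 .
$$
The **index** of a critical point is the largest dimension of a subspace of $C_c^\infty$ on which the Hessian is negative definite.

### Previous results

For $\sigma>1/3$, solitary waves were constructed by Kirchgässner [K] and Amick–Kirchgässner [AK]. For $\sigma<1/3$ they were constructed by Iooss–Kirchgässner [IK]. Multi-pulse waves were found in [BGT], and energy minimisers in [Bu, GW].

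Transverse instability and dimension breaking were proved for $\sigma>1/3$ by Groves–Haragus–Sun [GHS1, GHS2] (see also [PS]), and for $\sigma<1/3$ by Groves–Sun–Wahlén [GSW]. Rousset–Tzvetkov [RT] proved nonlinear transverse instability for $\sigma>1/3$. Shatah–Zeng [SZ] give a general construction of unstable manifolds for capillary waves.

These existence theorems, and the verifications of instability that rest on them, require small amplitude and nearly critical speed. Bridges [Br] has a long-wave instability criterion at any amplitude, but it assumes a branch of waves and a sign condition on it. Large waves were computed by Hunter and Vanden-Broeck [HV] in 1983. To my knowledge their existence has not been proved.

Global theories exist for solitary gravity waves [AT] and for periodic capillary–gravity waves (see [ASW]). For solitary waves, surface tension obstructs the monotonicity arguments that give compactness. For example, the recent continuation theorem of Du–Zou [DZ], for deep-water waves carrying a point vortex, retains loss of compactness as an alternative.

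### New results

**Theorem 1.** *Let $\sigma\ge1/2$ and $0<F<1$. There is a solitary wave of index exactly one satisfying*
$$
2\sigma(1-\cos\Theta)<\max\{1-F^2,\tfrac14\}^2. \tag{1.2}
$$
*There is also $\ell_0\in(0,\infty)$ with the following property. The three-dimensional water-wave equations, linearised at this wave, have a nonzero solution $e^{\nu t+i\ell z}(v(x),f(x))$ with $\nu>0$ and $v,f\in H^\infty$ whenever $0<|\ell|<\ell_0$. For $|\ell|\ge\ell_0$ they have no such solution with $\operatorname{Re}\nu>0$.*

**Theorem 2.** *For each $\sigma>0$ there is $C$ such that every solitary wave with $0<F<1$ satisfies*
$$
\inf(1+\eta)\le CF,\qquad 2\sigma(1-\cos\Theta)\ge1-CF .
$$

If $\sigma<1/2$, the second inequality is impossible for small $F$. Hence:

> **Non-overhanging solitary waves exist for every $F\in(0,1)$ if and only if $\sigma\ge1/2$.**

As $F\to0$, the troughs of the waves in Theorem 1 approach the bed, and $\Theta\to\arccos(1-\frac1{2\sigma})$. This is the contact angle of a static meniscus of height 1. For $\sigma=1/2$ the slopes become unbounded.

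**Theorem 3.** *For fixed $\sigma$, there is a solitary wave for almost every $F$ in each of the following ranges:*

- (a) $\sigma\ge3/8$, $0<F<1$ and $(1-F^2)^2<2\sigma$;
- (b) $\sigma\ge1/3$, $0<F^2\le3/4$ and $(1-F^2)^2<2\sigma$;
- (c) $\sigma\ge0.32$ and $0.4\le F\le0.6$.

We do not prove symmetry, uniqueness, continuous dependence on $F$, nonlinear instability or dimension breaking for these waves.

### Method

We apply a mountain-pass argument to a modified and regularised functional. Such modifications are used at small amplitude in [BST, Bu]. Here we remove the modification by evaluating the flow force at the steepest point of the surface, which needs no smallness. Our function $b$ below is a version of the flow force function of [KLW].

The monotonicity trick [St, J], with second-order information as in [FG], gives almost every speed; compare [BR] for the Gross–Pitaevskii equation. Two explicit inequalities (Proposition 5.2) then give every speed and a negative direction of the Hessian. The instability proof uses monotonicity in $\ell$, as in [RT].

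## 2. Flow under a graph

### 2.1 The kinetic energy

Let $\Sigma=\mathbb R\times(0,1)$. Setting $t=(1+y)/d$ and $\chi=t\eta+w$, Dirichlet's principle gives
$$
k(\eta)=\frac12\int\frac{\eta^2}{d}\,dx+k_1(\eta),\qquad
k_1(\eta)=\min_{w\in H^1_0(\Sigma)}\frac12\iint_\Sigma\Big[d\Big(w_x+\frac{t\eta'}{d}(1-w_t)\Big)^2+\frac{w_t^2}{d}\Big]dx\,dt. \tag{2.1}
$$
This is defined for $\eta\in H^1\cap C^1_b$ with $\inf d>0$. Below, $w$ denotes the minimiser.

**Lemma 2.1.** *In (i) and (ii), $C$ depends only on bounds for $\|\eta\|_{C^1}$ and $1/\inf d$.*

- (i) *$0\le k_1\le\frac16\int\eta'^2/d$, and $\|\nabla w\|_2^2+|k_1'(\eta)\eta|\le C\|\eta'\|_2^2$.*
- (ii) *$k'(\eta)\eta-2k(\eta)=\int g_\eta\,dx$, where*
$$|g_\eta|\le C(|\eta|+|\eta'|)\Big(\eta^2+\eta'^2+\int_0^1|\nabla w|^2dt\Big).$$
- (iii) *$k$ is smooth. Its derivatives are bounded on bounded subsets of $H^1\cap C_b^1$ on which $1/d$ is uniformly bounded.*
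- (iv) *If $\eta_n\to\eta$ in $C^1_{\rm loc}$ within such a set, then $g_{\eta_n}\to g_\eta$ in $L^1_{\rm loc}$. Also $k'(\eta_n)v\to k'(\eta)v$ and $k''(\eta_n)[v,v]\to k''(\eta)[v,v]$ for $v\in C_c^\infty$.*

*Proof.* The problem (2.1) is quadratic and uniformly coercive in $w$, with coefficients depending smoothly on $\eta$. This gives (iii). Comparison with $w=0$ gives the bounds on $k_1$ and $\nabla w$.

Since $w$ is stationary, we may compute $k_1'(\eta)\eta$ by differentiating the integrand along $(s\eta,sw)$ at $s=1$. This gives the rest of (i). It also gives (ii), because the quadratic terms cancel.

For (iv), $w_n$ converges weakly to $w$ by uniqueness for the limiting linear equation. Testing the difference of the equations with a cutoff times $w_n-w$ gives strong $H^1$ convergence on bounded parts of $\Sigma$. Both $g_\eta$ and the integrand of $k'(\eta)v$ are local in $(\eta,w)$, so they converge. Applying this to $\eta_n+sv$ and using the bound on $k'''$ gives convergence of $k''$. ∎

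For $\eta\in H^1\cap C_b^{1,a}$ with $a>0$, Hadamard's formula reads
$$
k'(\eta)v=\frac12\int(1-|\nabla\psi|^2)\,v\,dx. \tag{2.2}
$$
Single integrals are over the free surface unless stated otherwise.

### 2.2 Conformal variables

Now let $\eta\in H^\infty$ with $\eta>-1$, not necessarily a solution. The function $\omega=\psi_y+i\psi_x$ is holomorphic and tends to 1 at infinity. Hopf's lemma and the maximum principle give $u:=\psi_y>0$ on $\overline\Omega$.

The variation of $\psi$ in the direction $v$ is the harmonic function $\dot\psi$ equal to $-uv$ on the surface and to $0$ on the bed. Put $V=-\dot\psi/u$, so that $\nabla\cdot(u^2\nabla V)=0$. The variation of the surface value of $\nabla\psi$ is $\nabla\dot\psi+v\nabla u=-u\nabla V$. On the surface $\nabla\psi\,dx=u\,n\,ds$, where $n$ is the outer normal. So (2.2) and Green's formula give
$$
k''(\eta)[v,v]=\iint_\Omega|\nabla\dot\psi|^2-\int v^2\,\nabla\psi\cdot\nabla u\,dx=\iint_\Omega u^2|\nabla V|^2. \tag{2.3}
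$$

The complex potential $\zeta=\alpha+i\beta$, with $\beta=\psi$, maps $\Omega$ conformally onto $\Sigma$. Its inverse $Z$ satisfies
$$
Z'=1/\omega=re^{i\theta},\qquad |\theta|<\pi/2,\qquad \chi_\beta+i\chi_\alpha=Z'-1 .
$$
On the surface, $\tan\theta=\eta'$ and $ds=r\,d\alpha$. On the bed, $\theta=0$. In these variables,
$$
2k=\int\eta\,(r\cos\theta-1)\,d\alpha,\qquad 2k'(\eta)\eta=\int\eta\,(r-r^{-1})\cos\theta\,d\alpha. \tag{2.4}
$$

A bounded harmonic function $f$ on $\Sigma$ that vanishes on the bed satisfies
$$
f(\cdot,\beta)=\beta\,P_\beta*f(\cdot,1),\qquad f_\beta(\cdot,0)=P_0*f(\cdot,1), \tag{2.5}
$$
where the $P_\beta$ are probability densities. In particular $|\theta|\le\beta\Theta$. Also, the value $\rho$ of $Z'$ on the bed satisfies $\rho=1+P_0*\eta\ge\inf d$.

Write $q(\theta)=\sin\theta/\theta$ and $p(\theta)=1-q(\theta)^2$.

**Lemma 2.2.** *The function $b(x)=\int_{-1}^{\eta(x)}(\chi_y^2-\chi_x^2)\,dy$ satisfies*
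$$
b'=(1-|\nabla\psi|^2)\eta',\qquad b\ge d+\frac{q(\Theta)^2}{d}-2=\frac{\eta^2-p(\Theta)}{d}.
$$

*Proof.* We have $b=\operatorname{Im}\int(1-\omega)^2dZ=\operatorname{Im}\int(Z'+1/Z'-2)\,d\zeta$, along any path from the bed to the surface point. Differentiating along the surface gives the first claim.

Along an equipotential, $b=\int_0^1(r+r^{-1})\cos\theta\,d\beta-2$ and $\int_0^1r\cos\theta\,d\beta=d$. By Cauchy–Schwarz and $|\theta|\le\beta\Theta$,
$$
d\int_0^1r^{-1}\cos\theta\,d\beta\ge\Big(\int_0^1\cos\theta\,d\beta\Big)^2\ge q(\Theta)^2. \qquad∎
$$

**Lemma 2.3.** *If $|\eta'|\le K$ and $d\ge1/K$, then $\int_{x_0}^{x_0+1}|\nabla\psi|^{1+\gamma}dx\le C$ for all $x_0$. Here $\gamma>1$ and $C$ depend only on $K$.*

*Proof.* This is Zygmund's argument for conjugate functions. Choose $\gamma>1$ with $\gamma\arctan K<\pi/2$. The harmonic function $\operatorname{Re}\omega^\gamma$ is comparable to $r^{-\gamma}$. It extends evenly across the bed, where it is at most $K^\gamma$. Poisson's formula gives $\int r^{-\gamma}d\alpha\le C$ on every unit $\alpha$-interval of the surface.

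By Jensen's inequality, $\int r\cos\theta\,d\alpha\ge1/C$ on such an interval. So a unit $x$-interval corresponds to an $\alpha$-interval of bounded length. Finally, $|\nabla\psi|^{1+\gamma}dx\le r^{-\gamma}d\alpha$. ∎

We will use three elementary inequalities. For $0<\theta\le\pi/2$, with $c=\cos\theta$ and $q=q(\theta)$,
$$
q^2>\frac{1+2c}{3},\qquad q^3\ge c,\qquad q\le\frac{2+c}{3}. \tag{2.6}
$$
For the first, Taylor's formula bounds the difference below by $\theta^4/60-\theta^6/315>0$. The second follows from the first by the AM–GM inequality. The third is the classical Cusa–Huygens inequality. The first can be written as $p<\frac23(1-c)$.

## 3. A modified problem

Call $(\sigma,\lambda)$ **admissible with angle** $\theta_0\in(0,\pi/2)$ if $0<\lambda<\min(1,3\sigma)$, the number $E=2\sigma(1-\cos\theta_0)$ is at least $1/16$, and
$$
\Psi(d):=Ed-(1-d)^2(d-\lambda)-\lambda p(\theta_0)>0\qquad\text{for }0\le d\le\tfrac54. \tag{3.1}
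$$

**Lemma 3.1.** *All parameters in Theorem 3 are admissible. In cases (a) and (b) one may take $E=\max\{1-\lambda,\frac14\}^2$.*

*Proof.* In cases (a) and (b), write
$$\Psi=(d-\lambda)\big(E-(1-d)^2\big)+\lambda(E-p),$$
and note that $p<E/(3\sigma)$ by (2.6).

If $\lambda\le3/4$, the first term equals $(d-\lambda)^2(2-\lambda-d)\ge0$ and the second is positive.

If $\lambda>3/4$, then $E=1/16$ and $\sigma\ge3/8$, so the second term exceeds $\lambda E/9$. The first is negative only for $3/4<d<\lambda$. There $\lambda-d\le\lambda(1-d)$, so it is at least $-\lambda\max_{t\ge0}t(E-t^2)=-\lambda E/(6\sqrt3)$. Thus $\Psi>0$.

In case (c), take $\theta_0$ close to $\pi/2$, where $p=1-4/\pi^2<0.6$. Since $\Psi$ is affine in $\lambda$, it suffices to check $E=0.64$, $p=0.6$ and $\lambda\in\{0.16,0.36\}$. The two cubics are
$$
0.064-0.68d+(2.16-d)d^2,\qquad 0.144-1.08d+(2.36-d)d^2 .
$$
On $[0,1/3]$, replace $d$ inside the parentheses by $1/3$. The resulting quadratics are lower bounds and have negative discriminant. On $[1/3,5/4]$ both cubics are increasing. ∎

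Fix an admissible pair $(\sigma,\lambda_0)$ with angle $\theta_0$. By compactness there are $\theta_1\in(\theta_0,\pi/2)$ and a compact interval $\mathcal I\subset(0,\min(1,3\sigma))$, with $\lambda_0$ in its interior, such that (3.1) holds for all $\lambda\in\mathcal I$ with $p(\theta_1)$ in place of $p(\theta_0)$.

Choose a smooth even function $L$ such that:

- $L(\xi)=\sigma(\sqrt{1+\xi^2}-1)$ for $|\xi|\le\tan\theta_0$;
- $L''>0$, and $L''$ is constant for large $|\xi|$;
- the function $H(\xi)=\xi L'(\xi)-L(\xi)$ satisfies $2H(\tan\theta_1)\ge9/4$.

This is possible because $H'=\xi L''$. The function $H$ increases with $|\xi|$ to infinity, and $H(\tan\theta)=\sigma(1-\cos\theta)$ for $|\theta|\le\theta_0$.

For $\lambda\in\mathcal I$ and $0\le\varepsilon\le1$, define
$$
J(\eta)=J_{\lambda,\varepsilon}(\eta)=\int\Big[\frac\varepsilon2\eta''^2+L(\eta')+\frac12\eta^2\Big]dx-\lambda k(\eta).
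$$
A **solution** is a critical point $\eta>-1$ lying in $H^1\cap C_b^{1,a}$ for some $a>0$, and in $H^2$ if $\varepsilon>0$. It satisfies
$$
\big(L'(\eta')-\varepsilon\eta'''\big)'=\eta+\frac\lambda2(|\nabla\psi|^2-1). \tag{3.2}
$$
Solutions belong to $H^\infty$. Indeed, Schauder estimates and (3.2) first give $\eta\in C_b^\infty$. Then $\eta\in H^m$ implies that the trace of $\nabla\chi$ lies in $H^{m-1}$, and (3.2) gives $\eta\in H^{m+1}$.

Since $\lambda<\min(1,3\sigma)$ on $\mathcal I$, Lemma 2.1(i) and (ii) give $\delta_0>0$, independent of $\lambda$ and $\varepsilon$, such that
$$
\min\{2J(\eta),\,J'(\eta)\eta\}\ge\varepsilon\|\eta''\|_2^2+\delta_0\|\eta\|_{H^1}^2\qquad\text{if }\|\eta\|_{C^1}\le\delta_0. \tag{3.3}
$$
In particular, nonzero solutions have $\|\eta\|_{C^1}>\delta_0$.

Multiplying (3.2) by $2\eta'$ and using Lemma 2.2 gives conservation of flow force:
$$
2H(\eta')-2\varepsilon\eta'\eta'''+\varepsilon\eta''^2=\eta^2-\lambda b. \tag{3.4}
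$$

**Lemma 3.2.** *Every nonzero solution with $\varepsilon=0$ has $\Theta<\theta_0$, and is therefore a solitary wave.*

*Proof.* Evaluating (3.2) at a positive maximum shows that $\eta<\lambda/2$. The function $2H(\eta')-(\lambda/2-\eta)^2$ has derivative $\lambda|\nabla\psi|^2\eta'$, so it increases as we move uphill. Move uphill until the slope vanishes, possibly at infinity. There the function is nonpositive. Hence everywhere
$$
\sqrt{2H(\eta')}\le\lambda/2-\eta. \tag{3.5}
$$
Thus $2H(\eta')<9/4$, and so $\Theta<\theta_1$.

Suppose $\Theta\ge\theta_0$. At a steepest point $2H\ge E\ge1/16$, so $d<5/4$ there by (3.5). At that point, (3.4) and Lemma 2.2 give
$$Ed\le\eta^2(d-\lambda)+\lambda p(\theta_1).$$
This contradicts the choice of $\theta_1$ and $\mathcal I$. ∎

The derivations of (3.4) and (3.5) apply to any solitary wave, with $\varepsilon=0$ and $H=\sigma(1-\cos\theta)$. In particular, every solitary wave satisfies
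$$
2\sigma(1-\cos\theta)=\eta^2-\lambda b\le\eta^2-\lambda\,\frac{\eta^2-p(\Theta)}{d}. \tag{3.6}
$$

**Lemma 3.3.** *If a solution has $\|\eta\|_{H^1}+\int\eta^2/d\le K$, then $\|\eta\|_{C^{1,a}}+1/\inf d\le C$. Here $a>0$ and $C$ depend on $K$ but not on $\lambda$ or $\varepsilon$.*

*Proof.* At a steepest point $\eta'\eta'''\le0$. So (3.4) and $b\ge-2$ give $2H(\eta')\le\eta^2+2$ there, which bounds the slope. The bound on $\int\eta^2/d$ then keeps $d$ away from zero, because $\int_0^1(\inf d+Cx)^{-1}dx$ diverges as $\inf d\to0$.

By Lemma 2.3 and (3.2), the function $g=L'(\eta')-\varepsilon\eta'''$ is uniformly Hölder continuous. At a positive maximum of $\eta'(\cdot+h)-\eta'$,
$$
(\inf L'')\big(\eta'(x+h)-\eta'(x)\big)\le g(x+h)-g(x).
$$
Using both signs of $h$ gives the Hölder bound for $\eta'$. ∎

The next lemma is a concentration-compactness argument that we will use three times.

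**Lemma 3.4.** *Let $(\lambda_n,\varepsilon_n)\to(\lambda,\varepsilon)$ and $J_n=J_{\lambda_n,\varepsilon_n}$. Let $\eta_n\in H^2$ be bounded in $H^1\cap C_b^{1,a}$, and also in $H^2$ if $\varepsilon>0$. Suppose that:*

- *$1/d_n$ is uniformly bounded and $\|\eta_n\|_{C^1}\ge\delta_0$;*
- *$J_n(\eta_n)\le C_0$, where $C_0>0$;*
- *$J_n'(\eta_n)\to0$ in $H^{-2}$ and $J_n'(\eta_n)\eta_n\to0$;*
- *for some positive $\mu_n\to0$, there is no two-dimensional subspace on which $J_n''(\eta_n)\le-\mu_n\|\cdot\|_{H^2}^2$.*

*Then a subsequence of translates of $\eta_n$ converges in $C^1_{\rm loc}$ to a nonzero solution with $J_{\lambda,\varepsilon}\le C_0$ and index at most one.*

*Proof.* By Lemma 2.1(iv), every local limit of translates is a solution of index at most one. A nonzero limit has $C^1$ norm at least $\delta_0$ and bounded $C^{1,a}$ norm, so its $H^1$ norm is bounded below.

After passing to a subsequence, there is therefore a maximal finite, nonempty family of mutually diverging centres $x_n^1,\dots,x_n^j$ with nonzero local limits $\eta^1,\dots,\eta^j$. By maximality,
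$$
\lim_{T\to\infty}\ \limsup_{n\to\infty}\ \sup\big\{|\eta_n(x)|+|\eta_n'(x)|:\ \min_i|x-x_n^i|\ge T\big\}=0 .
$$
We have
$$
J(\eta)-\tfrac12J'(\eta)\eta=\int\Big[L(\eta')-\tfrac12\eta'L'(\eta')+\tfrac\lambda2g_\eta\Big]dx .
$$
Along $\eta_n$, Lemma 2.1 shows that this integrand converges near each centre and contributes negligibly far from all centres. Hence $\lim J_n(\eta_n)=\sum_iJ(\eta^i)$. Since $C_0>0$, at least one term of this sum is at most $C_0$. ∎

## 4. Almost every speed

**Proposition 4.1.** *There is $C_0$ such that, for almost every $\lambda\in\mathcal I$, there is a solitary wave with $\Theta<\theta_0$, $I\le C_0$ and index at most one.*

Countably many intervals $\mathcal I$ cover the admissible values of $\lambda$. So this proposition and Lemma 3.1 prove Theorem 3.

*Proof.* **Step 1: the minimax level.** Choose $\eta_1\in C_c^\infty$, $\eta_1>-1$, whose depth is a constant less than $\min\mathcal I$ on a long interval. If the interval is long enough, (2.1) gives $J(\eta_1)<0$ for all $\lambda\in\mathcal I$ and $\varepsilon\le1$.

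For $\varepsilon>0$, let $M_\varepsilon(\lambda)$ be the infimum of $\max J$ over paths from $0$ to $\eta_1$ in $\{\eta\in H^2:\eta>-1\}$. It is positive by (3.3) and nonincreasing in $\lambda$. The straight path gives $M_\varepsilon\le C_0-1$, with $C_0$ independent of $\lambda$ and $\varepsilon$. Hence $\int_{\mathcal I}|M_\varepsilon'|\le C_0$.

By Fatou's lemma, for almost every $\lambda$ there are $R<\infty$ and a sequence $\varepsilon\to0$ along which $M_\varepsilon'(\lambda)$ exists and $|M_\varepsilon'(\lambda)|\le R-3$. Fix such $\lambda$ and $\varepsilon$, and put $M=M_\varepsilon(\lambda)$.

For each small $\delta>0$, there is a path on which $J_{\lambda-\delta,\varepsilon}\le M+(R-1)\delta$. On this path
$$
J\le M+R\delta,\qquad\text{and}\qquad k\le R\ \text{ wherever }J\ge M-\delta. \tag{4.1}
$$
Let $\mathcal A=\{M/2\le J\le C_0,\ k\le R\}$. On $\mathcal A$, the quantities $\|\eta\|_{H^1}$, $\varepsilon\|\eta''\|_2^2$ and $\int\eta^2/d$ are bounded independently of $\varepsilon$. For fixed $\varepsilon$, this bounds the slope, and hence $1/d$. So the first three derivatives of $J$ are bounded by some $C$ on a uniform $H^2$-neighbourhood of $\mathcal A$.

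**Step 2: almost critical points.** Norms in this step are those of $H^2$ and its dual. Suppose there is $\mu>0$ such that each $\eta\in\mathcal A$ satisfies one of the following:

- (A) $J'(\eta)e<-\mu$ for some unit vector $e$;
- (B) $J''(\eta)\le-\mu\|\cdot\|^2$ on some two-dimensional subspace.

Choose $s_1>0$ small and then $s_2>0$ much smaller, independently of $\eta$ and $\delta$. In case (A), set $D_\eta=\{e\}$. Otherwise, let $D_\eta$ be the set of unit vectors $e$ in the subspace from (B) with $J'(\eta)e\le Cs_2$; this is an arc or a circle. Let $B_\eta$ be the ball of radius $s_2$ about $\eta$. Taylor's formula gives two facts.

1. The set $K_\eta=B_\eta+s_1D_\eta$ is path connected, and $J\le J(\eta)-\mu s_1^2/8$ on it.
2. For each $\xi\in B_\eta$ there is $e\in D_\eta$ such that $J(\xi+se)$ is nonincreasing on $[0,s_1]$ and at most $J(\xi)-\mu s^2/4$. In case (B), choose $e$ with $J'(\xi)e\le0$.

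Take an arc in $\mathcal A$. Choose successive points $\xi_0,\dots,\xi_n$ on it, including its endpoints, with consecutive distances less than $s_2/2$. By fact 2, there is a point of $B_{\xi_i}\cap B_{\xi_{i+1}}$ at which $J\le J(\xi_i)-\kappa$, where $\kappa=\mu s_2^2/16$. This point is joined by descending segments to both $K_{\xi_i}$ and $K_{\xi_{i+1}}$. Likewise, the endpoints descend to $K_{\xi_0}$ and $K_{\xi_n}$. So the endpoints can be joined by a path on which
$$
J\le\max\big\{J(\xi_0),\ J(\xi_n),\ \max_{\rm arc}J-\kappa\big\}.
$$

On the path (4.1), the set $\{J\ge M-\delta/2\}$ is covered by finitely many arcs in $\mathcal A$ whose endpoints are at level $M-\delta$. Replace each of them as above. If $R\delta<\kappa$, the new path has $\max J<M$, a contradiction.

Hence there are $\eta_n\in\mathcal A$ for which both (A) and (B) fail with $\mu=1/n$.

**Step 3: limits.** By (3.3) and $J(\eta_n)\ge M/2$, we have $\|\eta_n\|_{C^1}\ge\delta_0$ for large $n$. Lemma 3.4 gives a nonzero solution $\eta_\varepsilon$ with $J\le C_0$ and index at most one.

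By Fatou's lemma, $\|\eta_\varepsilon\|_{H^1}$ and $\int\eta_\varepsilon^2/(1+\eta_\varepsilon)$ are bounded independently of $\varepsilon$. Lemma 3.3 therefore lets us apply Lemma 3.4 again as $\varepsilon\to0$. By Lemma 3.2, the limit is a solitary wave with $\Theta<\theta_0$. Near this wave $J_{\lambda,0}=I$. ∎

## 5. Every speed, and a negative direction

Let $\eta$ be any solitary wave. Put
$$m=-\inf\eta\in[0,1),\qquad N=\sqrt{\lambda(\lambda+2m)}.$$
Integrate the identity in (3.6) with respect to $x$. Since $\int b\,dx=2k-2\iint_\Omega\chi_x^2$ and $\iint_\Omega\chi_x^2=\iint_\Sigma\sin^2\theta$, we obtain
$$
I(\eta)=\sigma\int\sin^2\theta\,ds-\lambda\iint_\Sigma\sin^2\theta. \tag{5.1}
$$

In conformal variables, (1.1) reads $2\sigma\theta_\alpha=\lambda/r-(\lambda-2\eta)r$. Multiply by a continuous function $\Phi(\theta)\ge0$ with $\Phi=O(\theta^2)$, and integrate. This gives $\lambda\int\Phi\,r^{-1}d\alpha\le(\lambda+2m)\int\Phi\,r\,d\alpha$. By Cauchy–Schwarz,
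$$
\lambda\int\Phi(\theta)\,d\alpha\le N\int\Phi(\theta)\,ds. \tag{5.2}
$$
If $\Phi$ is also convex, then (2.5), Jensen's inequality and (5.2) give
$$
\lambda\iint_\Sigma\Phi(\theta)\le N\int\Big(\int_0^1\Phi(t\theta)\,dt\Big)ds. \tag{5.3}
$$

**Lemma 5.1.** *Let $\sigma\ge1/2$ and $0<\lambda<1$, and assume (1.2). Put $\Theta_*=\max\{\Theta,\arccos\frac{15}{16}\}$. Then*
$$
N\,q(\Theta_*)<\tfrac12\cos\Theta_*\,(1+2\cos\Theta_*).
$$

*Proof.* **Case 1: $\cos\Theta\ge15/16$.** Then $p(\Theta)\le1/24$. Suppose $N^2>9/5$. Then $m>\frac{9}{10\lambda}-\frac\lambda2$, so $m>2/5$ and $\lambda+m>7/5$. At the deepest point, (3.6) gives
$$m^2(\lambda+m-1)\le\lambda p(\Theta)\le1/24.$$
But the left side exceeds $8/125>1/24$. Hence $N\le\sqrt{9/5}<\frac{15}{16}\cdot\frac{23}{16}$, which proves the claim.

**Case 2: $c:=\cos\Theta<15/16$.** Put $q=q(\Theta)$ and $E=2\sigma(1-c)\ge1-c>1/16$. By (1.2), $E<(1-\lambda)^2$. At a steepest point, (3.6) gives
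$$
(d-\lambda)(E-\eta^2)\le\lambda\,(p(\Theta)-E)<0 .
$$
If $d\le\lambda$, the left side would be nonnegative. So $d>\lambda$ and $\eta^2>E$. Also $\eta<1/4$ at this point, by (3.5). With $y=\sqrt{1-c}\in(\frac14,1)$, it follows that $\lambda<d<1-y$.

Put $t=1-\eta^2=d(2-d)\in(0,c)$ and $z=1+2c=3-2y^2$. Since $E\ge1-c$, (3.6) gives $\lambda(q^2-t)\le d(c-t)$. Using $m<1$ and $q^2>z/3>c$, we get
$$
N^2q^2\le\frac{2+\lambda}{2-d}\cdot\frac{t(c-t)}{1-t/q^2}<\frac{3-y}{1+y}\cdot\frac{t(c-t)}{1-3t/z}.
$$
By Cauchy–Schwarz,
$$
\frac{1-3t/z}{t(c-t)}=\frac1c\Big(\frac1t+\frac{y^2/z}{c-t}\Big)\ge\frac{(\sqrt z+y)^2}{c^2z}.
$$
The claim is $N^2q^2<c^2z^2/4$. It therefore suffices to show that
$$
4\,\frac{3-y}{1+y}\le z\,(\sqrt z+y)^2 .
$$
For $1/3\le y\le1$, we have $(3-y)/(1+y)\le z$ and $\sqrt z+y\ge2$. For $1/4\le y\le1/3$, the left side is at most $8.8$ and the right side is at least $\frac{25}{9}(\frac53+\frac14)^2>10$. ∎

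**Proposition 5.2.** *Under the hypotheses of Lemma 5.1,*
$$
I(\eta)\ge\frac1{48}\int\sin^2\theta\,ds\qquad\text{and}\qquad I''(\eta)[\eta,\eta]<0 .
$$

*Proof.* Lemma 5.1 and (2.6) give $N\le\frac{23}{16}q(\Theta_*)^2$. By (5.3) with $\Phi=\theta^2$,
$$
\lambda\iint_\Sigma\sin^2\theta\le\frac N3\int\theta^2ds\le\frac{23}{48}\int\sin^2\theta\,ds .
$$
With (5.1), this proves the first inequality.

For the second, write $c=\cos\theta$, $k'=k'(\eta)\eta$ and $k''=k''(\eta)[\eta,\eta]$. We first show that
$$
k''-4k'+6k\ge-4\iint_\Sigma\frac{\sin^4\theta}{c^2}. \tag{5.4}
$$

If $h$ is holomorphic on $\Sigma$, the field $\mathbf h=(\operatorname{Im}h,\operatorname{Re}h)$ is divergence free, and $\mathbf h\cdot\nabla\chi=\operatorname{Re}\big(h\,\overline{(Z'-1)}\big)$. Apply the divergence theorem in (2.4) with $h=Z'-1$ and with $h=Z'-\omega=(Z'-1)(1+\omega)$. This gives
$$
k=\frac12\iint_\Sigma|Z'-1|^2,\qquad k'=\frac12\iint_\Sigma|Z'-1|^2(1+u).
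$$

In (2.3) with $v=\eta$, the function $V-\chi$ vanishes on the boundary. So for square-integrable holomorphic $h$,
$$
k''=\iint_\Sigma u^2|\nabla V|^2\ge\iint_\Sigma\Big(2\,\mathbf h\cdot\nabla V-\frac{|h|^2}{u^2}\Big)=\iint_\Sigma\Big(2\,\mathbf h\cdot\nabla\chi-\frac{|h|^2}{u^2}\Big).
$$
Choose $h=(Z'-1)\,\omega\mu$ with $\mu=2\omega/(1+\omega)$. Since $\omega\mu=2\omega-\mu$ and $u=|\omega|c$, we obtain $k''-4k'+6k\ge\iint_\Sigma Q$, where
$$
Q=|Z'-1|^2\Big(1+2u-2\operatorname{Re}\mu-\frac{|\mu|^2}{c^2}\Big)
=\frac{|1-\omega|^2}{|1+\omega|^2}\Big(\frac1{|\omega|^2}+2u-3+4c^2-\frac4{c^2}\Big).
$$
Put $X=(1-u)^2$ and $Y=(\operatorname{Im}\omega)^2$. Using $|1-\omega|^2=X+Y$ and $|1+\omega|^2=X+Y+4u$, we find
$$
|\omega|^2|1+\omega|^2\Big(Q+\frac{4\sin^4\theta}{c^2}\Big)=(1+2u)X^2+2(2u-5)XY+\Big(2u-11+\frac{16}u\Big)Y^2 .
$$
This quadratic form has determinant $16/u-4$, so it is nonnegative for $0<u\le4$. For $u\ge4$ all its coefficients are positive, and $X,Y\ge0$. This proves (5.4).

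Since $I'(\eta)\eta=0$, we may write
$$I''(\eta)[\eta,\eta]=\big(I''(\eta)[\eta,\eta]-4I'(\eta)\eta+6I\big)-6I.$$
In the parentheses the gravity terms cancel, and surface tension contributes
$$\sigma\int\big[c^2\sin^2\theta-4\sin^2\theta+6(1-c)\big]ds.$$
So (5.1) and (5.4) give
$$
I''(\eta)[\eta,\eta]\le-\sigma\int W\,ds+\lambda\iint_\Sigma\Phi(\theta),
$$
where
$$W=(1-c)(4+10c-c^2-c^3),\qquad \Phi=2\sin^2\theta+4\tan^2\theta .$$
The function $\Phi$ is convex on $(-\pi/2,\pi/2)$. With $q=q(\theta)$, the last inequality in (2.6) gives
$$
\int_0^1\Phi(t\theta)\,dt=\frac qc\Big(4-c^2-\frac{3c}q\Big)\le\frac qc\cdot\frac{(1-c)(8+3c+c^2)}{2+c}\le\frac{q\,W}{c(1+2c)} .
$$
The final step holds because
$$(2+c)(4+10c-c^2-c^3)-(1+2c)(8+3c+c^2)=c(5+c)(1-c^2)\ge0.$$
By (5.3),
$$
I''(\eta)[\eta,\eta]\le-\int W\Big(\sigma-\frac{Nq}{c(1+2c)}\Big)ds .
$$
The quotient $q/(c(1+2c))$ increases with $|\theta|$. By Lemma 5.1, the right side is negative. ∎

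**Proof of existence and of the index statement in Theorem 1.** Let $\sigma\ge1/2$ and $0<\lambda_0<1$, and take $\theta_0$ from Lemma 3.1(a). Proposition 4.1 gives $\lambda_n\uparrow\lambda_0$ and waves $\eta_n$ with $\Theta<\theta_0$, $I\le C_0$ and index at most one. Since $\lambda_n\le\lambda_0$, these waves satisfy (1.2).

By Proposition 5.2, $\|\eta_n'\|_2$ is bounded. Also $-1<\eta_n<1/2$. By (3.6),
$$\lambda_n\big(\eta_n^2-p(\theta_0)\big)\le d_n\eta_n^2.$$
Since $p(\theta_0)<1$, this keeps $d_n$ away from zero.

Now (2.1) and Lemma 2.1(i) give
$$
3C_0\ge3I(\eta_n)-I'(\eta_n)\eta_n=\frac12\int\eta_n^2\Big[1-\lambda_n+\lambda_n\Big(1-\frac1{d_n}\Big)^2\Big]dx+O(\|\eta_n'\|_2^2).
$$
So $\eta_n$ is bounded in $H^1$. Lemmas 3.3, 3.4 and 3.2 yield a solitary wave at $\lambda_0$ that satisfies (1.2) and has index at most one.

By (2.3), its Hessian extends continuously to $H^1$, where $C_c^\infty$ is dense. Proposition 5.2 therefore shows that the index is exactly one. ∎

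## 6. Transverse instability

Let $\eta$ be the wave just constructed. Work in the frame where the steady velocity is $F(\psi_y,-\psi_x)$. Perturb the surface by $e^{\nu t+i\ell z}v(x)$ and the velocity potential by $e^{\nu t+i\ell z}\varphi(x,y)$, with $\ell>0$.

Then $\Delta\varphi=\ell^2\varphi$ in $\Omega$ and $\varphi_y=0$ on the bed. Let $f$ be the surface trace of $\varphi$, and put $G_\ell f=\varphi_y-\eta'\varphi_x$ on the surface. The operator $G_\ell:H^{1/2}\to H^{-1/2}$ is symmetric and coercive.

Put $Tv=F(uv)'$, with $u$ evaluated on the surface. The linearised kinematic and Bernoulli conditions are
$$
(\nu+T)v=G_\ell f,\qquad(\nu-T^*)f+A_\ell v=0,
$$
where
$$
A_\ell v=-\sigma(\cos^3\theta\;v')'+\big(\sigma\ell^2\cos\theta+1+\lambda\nabla\psi\cdot\nabla u\big)v .
$$
Eliminating $f$ gives $\mathcal M_\nu v=0$, with
$$\mathcal M_\nu=A_\ell+(\nu-T^*)G_\ell^{-1}(\nu+T):H^1\to H^{-1}.$$
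For real $\nu$ and $v$,
$$
\langle\mathcal M_\nu v,v\rangle=S_\ell[v]+\nu^2\langle G_\ell^{-1}v,v\rangle,\qquad S_\ell[v]=\langle A_\ell v,v\rangle-\langle G_\ell^{-1}Tv,Tv\rangle. \tag{6.1}
$$

**Dependence on $\ell$.** We have
$$
\langle G_\ell^{-1}Tv,Tv\rangle=\sup_{\varphi\in H^1(\Omega)}\Big\{2\int\varphi\,Tv\,dx-\iint_\Omega\big(|\nabla\varphi|^2+\ell^2\varphi^2\big)\Big\}.
$$
As $\ell\downarrow0$, this increases to the supremum with $\ell=0$.

That supremum equals $\lambda\iint|\nabla\dot\psi|^2$, with $\dot\psi$ as in (2.3). Indeed, by Stokes' theorem $\int\varphi\,Tv\,dx=F\iint\nabla\varphi\cdot\nabla\dot\phi$, where $\dot\phi$ is a harmonic conjugate of $\dot\psi$ with the appropriate sign. Moreover $\nabla\dot\phi$ is an $L^2$ limit of gradients of $H^1$ functions, as one sees by cutting off in $x$ on a growing scale.

By (2.3), it follows that $S_\ell[v]\to S_0[v]:=I''(\eta)[v,v]$ as $\ell\downarrow0$. We also have
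$$
S_\ell[v]-S_{\ell'}[v]\ge\sigma\cos\Theta\,(\ell^2-\ell'^2)\|v\|_2^2\quad(\ell\ge\ell'\ge0),\qquad S_0[v]\ge\delta\|v\|_{H^1}^2-C\|v\|_2^2. \tag{6.2}
$$
The second estimate holds because $k''(\eta)$ is bounded on $H^{1/2}$.

Let $\ell_0$ be the supremum of those $\ell$ for which $S_\ell$ takes a negative value. It is positive because $S_0[\eta]<0$, and finite by (6.2). By monotonicity and continuity, $S_\ell$ takes a negative value exactly when $\ell<\ell_0$.

**Instability for $0<\ell<\ell_0$.** Let $\mathcal Y$ be the $S_0$-orthogonal complement of $\eta$ in $H^1$. Since the index is one, $S_0\ge0$ on $\mathcal Y$. By (6.1) and (6.2), $\mathcal M_\nu$ is coercive on $\mathcal Y$ for every $\nu\ge0$.

The Lax–Milgram lemma gives a unique $v_\nu\in\eta+\mathcal Y$, continuous in $\nu$, such that $\mathcal M_\nu v_\nu$ annihilates $\mathcal Y$. Set $D(\nu)=\langle\mathcal M_\nu v_\nu,v_\nu\rangle$.

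The vector $v_0$ minimises $S_\ell$ on $\eta+\mathcal Y$. Every negative direction of $S_\ell$ has a multiple in this affine space, so $D(0)<0$.

For large $\nu$, the form (6.1) is positive definite on all of $H^1$. This follows from (6.2), the bound $\langle G_\ell^{-1}v,v\rangle\ge\delta\|v\|_{H^{-1/2}}^2$, and interpolation. So $D(\nu)>0$ for large $\nu$.

Hence $D(\nu)=0$ for some $\nu>0$. Then $\mathcal M_\nu v_\nu$ annihilates both $\mathcal Y$ and $v_\nu$, so it vanishes. The operator $A_\ell$ is elliptic of order two and the rest of $\mathcal M_\nu$ has order one. Thus $v_\nu$ and the corresponding $f$ lie in $H^\infty$.

**No growing mode for $\ell\ge\ell_0$.** Suppose $\mathcal M_\nu v=0$, with complex $\nu$ and $v\ne0$. Pairing with $\bar v$ gives
$$a_2\nu^2+ia_1\nu+a_0=0,\qquad a_2>0,\quad a_1\in\mathbb R,\quad a_0\ge0 .$$
Both roots are purely imaginary. This completes the proof of Theorem 1. ∎

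## 7. Slow waves: proof of Theorem 2

Let $\sigma>0$, and let $\eta$ be any solitary wave with $0<F<1$. Constants in this section depend only on $\sigma$. By (3.5), $|\eta|<1$. Put
$$
A=\sigma\int(1-\cos\theta)\,ds,\quad A_0=\sigma\int(1-\cos\theta)\,d\alpha,\quad U=\frac12\int\eta^2dx,\quad U_0=\frac12\int\eta^2d\alpha .
$$

The formula in the proof of Lemma 2.2 extends $b$ to a harmonic function on $\Sigma$. It vanishes on the bed, and $b_\beta=\operatorname{Re}(Z'+1/Z'-2)$. By (2.5) and (3.6),
$$
\lambda\,\frac{(\rho-1)^2}{\rho}=P_0*\big(\eta^2-2\sigma(1-\cos\theta)\big).
$$
By Jensen's inequality, $(\rho-1)^2\le P_0*\eta^2$. Let $\rho_0=\inf\rho\le1$. Using these two relations pointwise, and then integrating them, we get
$$
(1-\rho)^2\Big(1-\frac\lambda\rho\Big)\le2\sigma(1-\cos\Theta),\qquad U_0-A_0\le\frac{\lambda}{\rho_0}U_0. \tag{7.1}
$$

**An identity.** Green's formula and (2.4) give
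$$\int b\,\chi_\beta\,d\alpha=\int\eta\,b_\beta\,d\alpha=4k-2k'(\eta)\eta .$$
Also $\lambda k'(\eta)\eta=\sigma\int\sin^2\theta\,ds+2U$, because $I'(\eta)\eta=0$. Multiply the identity in (3.6) by $\chi_\beta=r\cos\theta-1$ and integrate in $\alpha$. The result is
$$
A+3U=2\lambda k+U_0-A_0. \tag{7.2}
$$

**A bound for $k$.** Write $\sqrt{Z'}=1+f$. By Cauchy's theorem,
$$\int\operatorname{Re}f^2\,d\alpha=\int_{\rm bed}(\sqrt\rho-1)^2d\alpha\le2U_0.$$
Since $2(\operatorname{Im}f)^2=r(1-\cos\theta)$, it follows that $\int|f|^2d\alpha\le2U_0+A/\sigma$. Also $\int\eta^2r\,d\alpha\le2U+A/\sigma$. By (2.4) and Cauchy–Schwarz,
$$
2k=\int\eta\,\operatorname{Re}\big(f\,(1+\sqrt{Z'})\big)\,d\alpha\le C(A+U+U_0). \tag{7.3}
$$

**Conclusion.** Suppose $\rho_0\ge2\lambda$. Then (7.1) and (5.2) give $U_0\le2A_0\le2\sqrt3\,A/F$. Inserting this into (7.1)–(7.3) yields
$$
A+3U\le\frac{CF}{\rho_0}(A+U).
$$
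So $\rho_0\le C_1F$ for some constant $C_1\ge2$. This also holds trivially when $\rho_0<2\lambda$. Since $\inf d\le\rho_0$, the first inequality of Theorem 2 follows.

If $C_1F<1$, then $\rho$ takes the value $C_1F$, because it is continuous and tends to 1 at infinity. At that point, (7.1) gives
$$
2\sigma(1-\cos\Theta)\ge(1-C_1F)^2(1-F)\ge1-(2C_1+1)F .
$$
If $C_1F\ge1$, the last lower bound is trivial. ∎
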